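\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Sharp blow-up for an SPDE in a half-line]{Sharp blow-up at an absorbing boundary for a second order SPDE in a half-line with positive feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the singularities of the problem
\begin{align*}
dV_t(x)&=\tfrac12(\sigma_M^2+\sigma_I^2)V_t''(x)\,dt-\sigma_MV_t'(x)\,dW_t+\alpha V_t'(x)\,dL_t,\quad x>0,\\
V_t(0)&=0,\qquad L_t=1-\textstyle\int_0^\infty V_t(x)\,dx,
\end{align*}
which is the supercooled Stefan problem with transport noise, for every initial law and every positive noise level. Almost surely, only finitely many singularities occur after any positive time, and each is a jump of $L$. Just before a jump the density is smooth up to the boundary, where it has value $1/\alpha$ and a strictly positive slope. The loss approaches a jump at time $T$ at the rate $(T-t)^{1/4}$. We find the exact constant, and show that the scaling limit is the square root of the running maximum of a Brownian motion. Arbitrarily weak noise therefore changes the blow-up exponent, whose generic value in the deterministic problem is $1/2$.
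\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix positive constants $\alpha$, $\sigma_M$ and $\sigma_I$, and let $W$ be a Brownian motion with respect to a filtration $(\F_t)_{t\ge0}$ satisfying the usual conditions. This paper concerns the stochastic partial differential equation (SPDE)
\begin{equation}\label{spde}
dV_t=\tfrac12(\sigma_M^2+\sigma_I^2)V_t''\,dt-\sigma_MV_t'\,dW_t+\alpha V_t'\,dL_t
\end{equation}
on $(0,\infty)$, where the origin is absorbing and $L_t=1-\int V_t$ is the mass lost by time $t$. Since $L$ may jump, the equation is understood through its particle representation. Let $X_0>0$ and a Brownian motion $B$ be independent of each other and of $\F_\infty$. A \emph{physical solution} is an adapted c\`adl\`ag process $L$ satisfying
\begin{gather}
X_t=X_0+\sigma_MW_t+\sigma_IB_t-\alpha L_t,\qquad \tau=\inf\{t\ge0:X_t\le0\},\nonumber\\
L_t=\PP(\tau\le t\mid\F_\infty),\qquad
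L_t-L_{t-}=\inf\Bigl\{x>0:\int_0^{\alpha x}V_{t-}(y)\,dy<x\Bigr\}\label{phys}
\end{gather}
for $t>0$. Here $V_t$ is the conditional density of $X_t$ on $\{\tau>t\}$ given $\F_\infty$, and $V_{t-}$ is that of $X_{t-}$ on $\{\tau\ge t\}$. The last condition, which goes back to \cite{DIRT}, selects the smallest admissible jump. We determine how often, and in what way, such a solution blows up.

The equation describes a large pool of particles with individual noises $\sigma_IB$ and a common noise $\sigma_MW$. In the credit model of \cite{Bush}, a particle is a firm's distance to default and $W$ is a market factor. The term $\alpha L$ adds contagion: each default pushes the survivors towards the boundary, and a jump of $L$ is a macroscopic default cascade \cite{HLS,NS,LS21}. After a change of variables, \eqref{spde} is also the supercooled Stefan problem with transport noise \cite{LS24}.

When $\alpha=0$ the equation is linear, and the common noise makes the boundary behaviour worse. Krylov \cite{Krylov} showed that the Dirichlet condition holds at all times, although the H\"older exponent can be very small; see \cite{Ger} for variable coefficients. Ledger \cite{Ledger} related the mean-square degeneracy of the derivatives at the origin to Brownian motion in a wedge. When $\alpha>0$, the Dirichlet condition itself can fail.

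The closest work is as follows. For $\sigma_M>0$, Ledger and S\o jmark \cite{LS21,LS24} construct physical solutions, and show that jumps have positive probability when part of the initial density exceeds $1/\alpha$. To our knowledge, nothing has been proved about the number or the shape of these blow-ups. For $\sigma_M=0$ much more is known. Delarue, Nadtochiy and Shkolnikov \cite{DNS} developed a regularity theory, and Mu\~noz \cite{Munoz} proved that jumps do not accumulate at positive times. The generic deterministic blow-up was described by Herrero and Vel\'azquez \cite{HV}. It has
\begin{equation}\label{hv}
L_{T-}-L_{T-h}\asymp\sqrt{h\log\log(1/h)},
\end{equation}
and its final density has infinite slope at the boundary. The next two theorems show that \emph{this type of blow-up almost surely does not occur once there is any common noise}. They apply to every physical solution, with no condition on the law of $X_0$.

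\begin{thm}[Regularity]\label{Reg}
With probability one, the following hold.
\begin{enumerate}
\item[(i)] For every $t_*>0$, $L$ has finitely many jumps in $[t_*,\infty)$.
\item[(ii)] If $t>0$ is not a jump time, then $V_s(x)\to0$ as $(s,x)\to(t,0)$, and near $t$ the process $L$ is H\"older continuous of every order less than $1/2$.
\item[(iii)] If $T>0$ is a jump time, then $V_{T-}$ is infinitely differentiable on $[0,\infty)$, with
\[
V_{T-}(0)=1/\alpha\qquad\text{and}\qquad 0<V_{T-}'(0)<\infty.
\]
\end{enumerate}
\end{thm}

Thus every singular time is a jump time, and all jumps have the same local profile. The approach to a jump can also be computed exactly.

\begin{thm}[Blow-up rate]\label{Rate}
With probability one, at every jump time $T>0$ the quantity $J(h):=\min_{h\le s\le\sqrt h}(W_{T-s}-W_T)$ satisfies $J(h)=h^{1/2+o(1)}$, and
\begin{equation}\label{rate}
L_{T-}-L_{T-h}\sim\left(\frac{2\sigma_MJ(h)}{\alpha^3V_{T-}'(0)}\right)^{1/2}=h^{1/4+o(1)}\qquad\text{as }h\downarrow0.
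\end{equation}
Furthermore, let $T$ be the first jump time after a deterministic $t_*>0$, and suppose $\PP(T<\infty)>0$. Conditionally on $\{T<\infty\}$, the law of $T$ has a density, and
\[
\left(\frac{L_{T-}-L_{T-hs}}{h^{1/4}}\right)_{s\in[0,1]}\Longrightarrow
\left(\Bigl(\frac{2\sigma_M\max_{r\le s}\widetilde W_r}{\alpha^3V_{T-}'(0)}\Bigr)^{1/2}\right)_{s\in[0,1]}
\]
in the uniform topology, where $\widetilde W$ is a Brownian motion independent of $V'_{T-}(0)$.
\end{thm}

In financial terms, \emph{every cascade is triggered by a new local low of the market factor}. The individual volatility enters \eqref{rate} only through the slope.

The mechanism is simple to describe. Let $G_t$ be the integral of $1-\alpha V_t$ from the origin to the first point at which $V_t=1/\alpha$. This \emph{gap} has martingale part $\sigma_MW$ and a negative drift proportional to the slope of $V_t$ at that point, and blow-up occurs when it closes. Without noise the drift must close the gap alone, and the slope diverges. With noise there is, at every scale, a fixed chance that the gap closes before the slope can double. The slope therefore stays finite. Equating the gap over a distance $r$, which is of order $r^2$, with a Brownian increment $\sqrt h$ then gives $r\approx h^{1/4}$.

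Several tools come from earlier work. Integrating the density in space is a classical device for the deterministic problem \cite{FP}. We count level crossings with Angenent's theorem \cite{Angenent}, in the spirit of the count of monotonicity changes in \cite{DNS}. The proof of part (ii) follows Krylov's argument \cite{Krylov}. The new ingredients are the multiscale analysis of the gap and the proof that the slope cannot vanish.

Section 2 introduces the gap and states the main probabilistic estimate, Proposition \ref{Sep}. That estimate is proved in Section 3, and the two theorems are deduced in Sections 4 and 5.

\section{The solution in a moving frame}

Dividing $X$ by $\sigma_I$ changes neither $L$ nor the ratio $\sigma_M/(\alpha^3V'_{T-}(0))$, so from now on $\sigma_I=1$. A function is called \emph{caloric} if it solves $w_t=\frac12w_{xx}$. We write $p_t$ for the heat kernel and $Q$ for the upper tail of the standard normal law. The letter $\beta$ denotes an auxiliary Brownian motion, with expectation $\mathrm E$.

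\subsection*{Construction}

Put
\[
Z:=-\sigma_MW,\qquad \Lambda:=\alpha L,\qquad g:=\Lambda+Z.
\]
We call $g$ the \emph{front}. It is c\`adl\`ag and jumps only upwards. Given $\F_\infty$, the process $X_0+B$ is a Brownian motion killed when it reaches $g$. Let $u(t,x):=\alpha V_t(x-g(t))$ on the open set $D:=\{(t,x):t>0,\ x>g(t)\}$, and let $u:=0$ elsewhere. By time reversal, for $0<s<t$,
\begin{equation}\label{back}
u(t,x)=\mathrm E\bigl[u(s,x+\beta_{t-s});\ x+\beta_r>g(t-r)\text{ for all }r\le t-s\bigr].
\end{equation}
Also $u(t,x)\le\alpha\mathbf E[p_t(x-X_0)]$. Hence $u\to0$ as $x\to\infty$, locally uniformly in $t>0$, and $u$ is bounded away from time zero. We write $C_0\ge1$ for a deterministic bound on $u$ over the times under consideration.

Define the \emph{potential}
\[
m(t,x):=x-\alpha+\int_x^\infty u(t,y)\,dy.
\]
Since the surviving mass is $\alpha-\Lambda_t$, we have
\begin{equation}\label{mprop}
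m(t,g(t))=Z_t,\qquad m_x=1-u.
\end{equation}
For $t\ge s$, let $u^s(t,\cdot):=p_{t-s}*u(s,\cdot)$ and $m^s(t,\cdot):=p_{t-s}*m(s,\cdot)$. These are the functions obtained by switching off the killing at time $s$, so $u\le u^s$ and $m\le m^s$. Let $\varpi$ be $\alpha$ times the conditional law of $(\tau,X_0+B_\tau)$. It has mass at most $\alpha$ and is carried by $\{(r,y):y\le g(r)\}$. The strong Markov property gives
\begin{equation}\label{duh}
m^{s'}(t,x)=m^s(t,x)-\int_{(s,s']\times\mathbf R}Q\Bigl(\frac{x-y}{\sqrt{t-r}}\Bigr)\varpi(dr,dy),\qquad s\le s'\le t.
\end{equation}
Taking $s'=t$ shows that $m$ and $u$ are smooth and caloric in $D$. In particular, the left limits $m(t-,\cdot)$ and $u(t-,\cdot)$ exist and are analytic on $(g(t-),\infty)$. The jump condition in \eqref{phys} becomes
\begin{equation}\label{jump}
g(t)=\inf\{x>g(t-):m(t-,x)>Z_t\}.
\end{equation}

\subsection*{Properties}

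A fast front has little effect on the region ahead of it.

\begin{lem}[Linear barrier]\label{Bar}
Let $\Gamma$ be an affine function of time with slope $v>0$, and suppose $g\le\Gamma$ on $[s,t]$. Then, for $x\ge\Gamma(t)$,
\[
0\le(u^s-u)(t,x)\le C_0e^{-2v(x-\Gamma(t))},\qquad (m^s-m)(t,\Gamma(t))\le \frac{C_0}{2v}.
\]
\end{lem}

\begin{proof}
By \eqref{back}, $u^s-u$ is at most $C_0$ times the probability that $x+\beta_r$ ever meets $\Gamma(t)-vr$. This is the first bound, and integrating it in $x$ gives the second.
\end{proof}

We need a weak form of Krylov's square root law \cite{Krylov}.

\begin{lem}\label{Sqrt}
Almost surely, $\liminf_{h\downarrow0}h^{-1/2}\osc_{[t-h,t]}W<\infty$ for every $t>0$.
\end{lem}

\begin{proof}
Extend $W$ to a two-sided Brownian motion. Put $\omega_j(t)=2^j\osc_{[t-4^{-j},t]}W$, and let $\eta_j$ be $2^j$ times the oscillation over $[t-4^{-j},t-4^{-j-1}]$. As $\omega_j\le\eta_j+\omega_{j+1}/2$,
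\[
\sum_{j=1}^n\omega_j\le2\sum_{j=1}^n\eta_j+\omega_{n+1}.
\]
The terms on the right are independent and have Gaussian tails, so the sum exceeds $An$ with probability at most $C^ne^{-An}$. Take $A$ large and apply the Borel--Cantelli lemma to the points $t'\in4^{-n}\mathbf Z$ in a bounded interval. If $t\le t'\le t+4^{-n}$ and $j<n$, then $\omega_{j+1}(t)\le2\omega_j(t')$. Hence the Ces\`aro averages of $\omega_j(t)$ are bounded for every $t$.
\end{proof}

\begin{defn}
A time $t>0$ is \emph{subcritical} if, for some $\eps,r>0$, we have $u\le1-\eps$ on $[t-r,t)\times(-\infty,g(t-)+r]$. Otherwise it is \emph{critical}.
\end{defn}

\begin{lem}\label{Sub}
With probability one, the following hold.
\begin{enumerate}
\item[(a)] The subcritical times form an open dense set, on which $g$ is continuous.
\item[(b)] If $u\le1$ on $[t-r,t)\times(-\infty,g(t-)+r]$ for some $r\in(0,t)$, then $t$ is subcritical.
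\item[(c)] If $t$ is subcritical, then $u(s,x)\to0$ as $(s,x)\to(t,g(t))$, and near $t$ the process $\Lambda$ is H\"older continuous of every order less than $1/2$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By \eqref{jump}, there is no jump at a subcritical time $t$. The inequality $u\le u^t$ extends the bound in the definition, with smaller $\eps$ and $r$, to slightly later times. Hence the set is open.

For almost every $t$, $\Lambda$ is differentiable at $t$ and $\limsup_{h\downarrow0}(Z_{t-h}-Z_t)/\sqrt h=\infty$. Given $A$, we can then find a small $h$ with $g(t-h)\ge g(t)+(A+1)\sqrt h$. It follows that $u\le u^{t-h}\le C_0Q(A)$ on $[t-h,t]\times(-\infty,g(t)+\sqrt h]$. Taking $A$ large shows that $t$ is subcritical.

(b) Stop the backward path in \eqref{back} when it reaches the level $g(t-)+r$ or the time $t-r$. Then $1-u(s,x)$ is at least the probability that the path stays below that level and is below $g(t-r)$ at time $t-r$. This probability is bounded below for $s\in[t-r/2,t)$ and $x\le g(t-)+r/2$.

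(c) Let $s<s'$ be close to $t$, and put $\lambda=\Lambda_{s'}-\Lambda_s$ and $\omega=\osc_{[s,s']}Z$. On $[s,s']$ the front stays below $g(s)+\lambda+\omega$. Counting the mass that can reach this level gives
\[
\lambda\le(1-\eps)(\lambda+\omega)+C_0\sqrt{s'-s}.
\]
So $\lambda\le\eps^{-1}(\omega+C_0\sqrt{s'-s})$, which proves the H\"older continuity.

By Lemma \ref{Sqrt}, there are also $A<\infty$ and $h_n\downarrow0$ with $g(t-h_n)\ge g(t)-A\sqrt{h_n}$. By Blumenthal's law, almost surely $g(t)+\beta_{h_n}<g(t-h_n)$ for infinitely many $n$. Hence there is a finite set of times $t-h_n$ such that, with probability as close to one as we like, the backward path from $(t,g(t))$ is strictly below $g$ at one of them. The same holds for all nearby starting points, and \eqref{back} gives $u\to0$.
\end{proof}

\subsection*{The gap}

We use the following case of Angenent's theorem \cite{Angenent}. Let $w$ be caloric on $[t_1,t_2]\times[x_1,x_2]$ and non-zero on the sides $x=x_1$ and $x=x_2$. Then, for $t>t_1$, the number of zeros of $w(t,\cdot)$ is finite and non-increasing, and it drops strictly across any time at which there is a multiple zero.

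Let $N(t)$ be the number of zeros of $1-u(t,\cdot)$. On an interval of subcritical times, $1-u$ is positive near the front and near $+\infty$, locally uniformly in time. The theorem therefore applies on thin rectangles, and its conclusions hold for $N$ on the whole interval.

For rational $q>0$, let $\Omega_q\in\F_q$ be the event that $q$ is subcritical, $N(q)\ge1$, and all zeros of $1-u(q,\cdot)$ are simple. On $\Omega_q$, let $S$ be the first later time that is critical or has a multiple zero. On $[q,S)$ the zeros move along smooth curves. Let $\gamma(t)$ be the smallest zero, and define
\[
\kappa_t:=u_x(t,\gamma(t))>0,\qquad M_t:=m(t,\gamma(t)),\qquad G_t:=M_t-Z_t.
\]
By \eqref{mprop}, $m(t,\cdot)$ increases strictly from $Z_t$ to $M_t$ on $[g(t),\gamma(t)]$, and $0<G_t\le\gamma(t)-g(t)$. Since $m$ is caloric and $m_x(t,\gamma(t))=0$,
\begin{equation}\label{dG}
dM_t=-\tfrac12\kappa_t\,dt,\qquad dG_t=\sigma_M\,dW_t-\tfrac12\kappa_t\,dt.
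\end{equation}
Set $M_t:=M_{S-}$ for $t\ge S$, so that the \emph{gap} $G=M-Z$ is continuous and adapted on $[q,\infty)$. Finally, let $\mathcal E_q\subseteq\Omega_q$ be the event that $S$ is finite and critical.

\begin{lem}\label{First}
If a critical time $T$ is preceded by an interval of subcritical times, then for some rational $q$ the event $\mathcal E_q$ occurs and $S=T$. On $\mathcal E_q$, the time $S$ is the first zero of $G$.
\end{lem}

\begin{proof}
Just before $T$ the count $N$ is constant, so all zeros are simple. By Lemma \ref{Sub}(b), $N\ge1$ there. This proves the first claim. If $G_S>0$, then $\gamma-g$ is bounded below just before $S$, and Lemma \ref{Sub}(b) shows that $S$ is subcritical.
\end{proof}

The main estimate says that the front keeps much further from $\gamma$ than the diffusive distance $(T-t)^{1/2}$.

\begin{prop}[Separation]\label{Sep}
Almost surely on $\mathcal E_q$, writing $T=S$, there are $t_0<T$ and a non-decreasing function $\chi\le\gamma$ on $[t_0,T)$ with the following property. For every $\eps>0$ and all $t$ close enough to $T$,
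\[
G_t\ge(T-t)^{1/2+\eps}\qquad\text{and}\qquad\chi(t)-g(t)\ge(T-t)^{1/4+\eps}.
\]
\end{prop}

\section{Proof of Proposition \ref{Sep}}

We work on $\Omega_q$, with $C_0$ a bound for $u$ after time $q$. Let
\[
\theta(\delta):=\inf\{t\ge q:G_t\le\delta\}.
\]
For $t\in[q,S)$ and $0<b<G_t$, let $\xi(t,b)$ be the point of $(g(t),\gamma(t))$ at which $m(t,\cdot)=M_t-b$. Put
\[
\K(t,b):=\sup\{|u_x(t,x)|:x\ge\xi(t,b)\},
\]
and note that $\kappa_t\le\K(t,b)$. We use the interior estimate: if $w$ is caloric and $|w|\le A$ on $(t-r^2,t]\times(x-r,x+r)$, then $|w_x(t,x)|\le CA/r$.

The first two lemmas are pathwise. We begin with a bound of the size that scaling suggests.

\begin{lem}\label{Crude}
There is a constant $C_1$, depending only on $C_0$, such that on $\mathcal E_q$ we have $\K(\theta(\delta),\delta/2)\le C_1/\delta$ for all sufficiently small $\delta$.
\end{lem}

\begin{proof}
Choose $\eta\le1/64$ so small that $C_1:=CC_0/\sqrt\eta<1/(2\eta)$, where $C$ is the constant in the interior estimate. Let $q+\eta\delta^2\le t\le\theta(\delta)$, and suppose that
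\begin{equation}\label{boot}
\kappa\le1/(2\eta\delta)\quad\text{on }[q,t].
\end{equation}
Take $s\in[t-\eta\delta^2,t]$. By \eqref{dG}, $M_s\le M_t+\delta/4$, so $Z_s\le M_t-3\delta/4$. By \eqref{mprop}, $m(s,y)\le Z_s+(y-g(s))^+$ for all $y$. Writing $\xi=\xi(t,\delta/2)$, we obtain
\[
M_t-\frac\delta2=m(t,\xi)\le m^s(t,\xi)\le M_t-\frac{3\delta}4+(\xi-g(s))^++\frac\delta8 .
\]
Thus $g(s)\le\xi-\delta/8$ for all such $s$. The interior estimate with $r=\sqrt\eta\,\delta$ gives
\[
\kappa_t\le\K(t,\delta/2)\le C_1/\delta<1/(2\eta\delta).
\]
For small $\delta$ we have $\theta(\delta)>q+\eta\delta^2$, and \eqref{boot} holds at $t=q+\eta\delta^2$. By continuity of $\kappa$, it persists up to $\theta(\delta)$.
\end{proof}

Next we show that a slope bound is almost preserved over a time much longer than $b^2$, the time a Brownian motion needs to cross a gap of size $b$.

\begin{lem}[One stage]\label{Stage}
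There is $c_1\in(0,1/2)$, depending only on $C_0$, with the following property. Let $b,K>0$, and put $\ell=\sqrt{b/K}$ and $\eps=\sqrt{Kb}$. Suppose that $q\le t_0<t_1<S$ and
\[
G\ge5b\text{ on }[t_0,t_1],\qquad\K(t_0,4b)\le K,\qquad\eps\le c_1,\qquad t_1-t_0\le c_1b\ell .
\]
Then, for every $t\in[t_0,t_1]$,
\[
g(t)+\ell/6\le\xi(t_0,2b)\le\xi(t,b)\qquad\text{and}\qquad\K(t,b)\le(1+\eps)K.
\]
\end{lem}

\begin{proof}
Note that $b=\eps\ell$ and $K=\eps/\ell$. Write $x_j=\xi(t_0,jb)$ for $j=2,3,4$. On $[x_4,\gamma(t_0)]$ the function $m_x(t_0,\cdot)$ is non-negative and $K$-Lipschitz, and it vanishes at the right end. Hence $m_x^2\le2K(M_{t_0}-m)\le8\eps^2$ there, and so
\[
x_3-x_4\ge\ell/3,\qquad x_2-x_3\ge\ell/3 .
\]

\emph{The free evolution.} The function $u(t_0,\cdot)$ is the sum of the $K$-Lipschitz function $u(t_0,\cdot\vee x_4)$ and a function supported in $(-\infty,x_4]$ and bounded by $C_0$. Also $t-t_0\le\eps\ell^2$. For $x\ge x_3$ and small $c_1$, this gives
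\begin{equation}\label{free}
|u^{t_0}_x(t,x)|\le K+C_0p_{t-t_0}(x-x_4)\le K+\frac{CC_0}{\ell}e^{-1/(36\eps)}\le(1+\eps/2)K .
\end{equation}
As $\partial_tm^{t_0}=-\frac12u^{t_0}_x$ and $K(t_1-t_0)\le c_1\eps b\le b/4$, it follows that
\begin{equation}\label{freem}
|m^{t_0}(t,x)-m(t_0,x)|\le b/4\qquad\text{for }x\ge x_3 .
\end{equation}

\emph{The front.} Let $v=C_0/b$ and $\Gamma(t)=x_3+v(t-t_0)$. If $c_1C_0\le1/6$, then $\Gamma\le x_2-\ell/6$ on $[t_0,t_1]$. We have $g(t_0)<\Gamma(t_0)$. If $g$ first met $\Gamma$ at a time $t\le t_1$, then Lemma \ref{Bar} and \eqref{freem} would give
\[
Z_t=m(t,\Gamma(t))\ge m(t_0,x_3)-\frac b4-\frac b2\ge M_{t_0}-4b\ge M_t-4b .
\]
This contradicts $G_t\ge5b$. Hence $g<\Gamma\le x_2-\ell/6$ throughout.

\emph{The slope.} By Lemma \ref{Bar}, the function $w=u^{t_0}-u$ is at most $C_0e^{-C_0/(6\eps)}$ on $\{x\ge x_2-\ell/12\}$. It is caloric there and vanishes at time $t_0$, so it remains caloric when extended by zero to earlier times. For $x\ge x_2$ and small $c_1$, the interior estimate gives
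\[
|w_x|\le CC_0\ell^{-1}e^{-C_0/(6\eps)}\le\eps K/2.
\]
Together with \eqref{free}, this shows that $|u_x|\le(1+\eps)K$ for $x\ge x_2$.

It remains to prove that $\xi(t,b)\ge x_2$. As long as $\gamma\ge x_2$ we have $\kappa\le2K$, and so $M_t\ge M_{t_0}-b/4$. Then \eqref{freem} gives
\[
m(t,x_2)\le m^{t_0}(t,x_2)\le M_{t_0}-2b+b/4\le M_t-3b/2 .
\]
Therefore the continuous curve $\gamma$ never reaches $x_2$, and $\xi(t,b)>x_2$.
\end{proof}

We now use the noise. Since $M$ is non-increasing, the gap closes at least as quickly as it would without drift. By the strong Markov property of $Z$, the times $\theta(\delta)$ are finite, and for $0\le\delta'<\delta$,
\begin{equation}\label{hit}
\PP\bigl(\theta(\delta')-\theta(\delta)\le s\mid\F_{\theta(\delta)}\bigr)\ge\PP\bigl(\max_{[0,s]}Z\ge\delta\bigr)=2Q\Bigl(\frac{\delta}{\sigma_M\sqrt s}\Bigr).
\end{equation}

Fix $a\in(0,1/2]$ with $2C_1a\le c_1^2$. For $\delta>0$ and $j\ge0$, set $K=C_1/\delta$ and $b_j=a\delta4^{-j}$. Let $t_0=\theta(\delta)$, and let $t_j=\theta(5b_j)$ for $j\ge1$. Define the event
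\[
A_\delta:=\bigl\{t_j-t_{j-1}\le c_1b_j^{3/2}(2K)^{-1/2}\text{ for every }j\ge1\bigr\}.
\]
The time allowed at stage $j$ is $c_2\delta^28^{-j}$, where $c_2>0$ does not depend on $\delta$, while $G_{t_{j-1}}\le20\delta4^{-j}$. So \eqref{hit} gives, for a constant $C_2$,
\[
\PP(A_\delta\mid\F_{\theta(\delta)})\ge\prod_{j\ge1}2Q(C_22^{-j/2})=:p_0>0,
\]
and $p_0$ does not depend on $\delta$.

For each $k$, the event $\bigcup_{i\ge k}A_{2^{-i}}$ belongs to $\bigvee_n\F_{\theta(2^{-n})}$. Its conditional probability given $\F_{\theta(2^{-n})}$ is at least $p_0$ for all $n\ge k$. By L\'evy's zero--one law it occurs almost surely. Hence $A_\delta$ occurs for arbitrarily small $\delta$.

On $\mathcal E_q$, choose such a $\delta$ for which Lemma \ref{Crude} applies. Put $K_0=K$ and
\[
K_j=\bigl(1+\sqrt{K_{j-1}b_j}\bigr)K_{j-1}.
\]
Inductively, $\sqrt{K_{j-1}b_j}\le c_12^{-j}$ and $K_j\le e^{c_1}K\le2K$. We have $\K(t_0,b_0)\le K_0$ and $b_{j-1}=4b_j$. So Lemma \ref{Stage} applies successively on the intervals $[t_{j-1},t_j]$, with parameters $b_j$ and $K_{j-1}$, and yields $\K(t_j,b_j)\le K_j$.

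The times $t_j$ increase to $T$, by Lemma \ref{First}. Define $\chi(t):=\xi(t_{j-1},2b_j)$ for $t\in[t_{j-1},t_j)$. Lemma \ref{Stage} shows that $\chi\le\gamma$, and that $\chi$ is non-decreasing because
\[
\xi(t_{j-1},2b_j)\le\xi(t_j,b_j)\le\xi(t_j,2b_{j+1}).
\]
It also gives
\begin{equation}\label{sepb}
\chi(t)-g(t)\ge\tfrac16\sqrt{b_j/(2K)}\qquad\text{for }t\in[t_{j-1},t_j).
\end{equation}

Finally, \eqref{hit} gives $\PP(\theta(0)-\theta(\delta')>(\delta')^{2-\eps})\le C(\delta')^{\eps/2}$. Apply the Borel--Cantelli lemma along dyadic levels and use the monotonicity of $\theta$. Almost surely on $\mathcal E_q$, for each $\eps>0$, we get $T-\theta(\delta')\le(\delta')^{2-\eps}$ for all small $\delta'$. Since $t\ge\theta(G_t)$, this implies $T-t\le G_t^{2-\eps}$ for $t$ near $T$. It also implies $T-t\le(20b_j)^{2-\eps}$ on $[t_{j-1},t_j)$ for large $j$. With \eqref{sepb}, these are the two required bounds. \qed

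\section{Proof of Theorem \ref{Reg}}

Until the last subsection we fix $q$, work on $\mathcal E_q$, and write $T=S$ and $x_0=g(T-)$. Implied constants may be random, and $O(H^\infty)$ means $O(H^n)$ for every $n$.

\subsection*{The profile at a critical time}

\begin{lem}\label{Smooth}
Almost surely, $\gamma(t)\to x_0$ as $t\uparrow T$, the function $m(T-,\cdot)$ is smooth on $[x_0,\infty)$, and
\[
u(T-,x_0)=1,\qquad \kappa:=u_x(T-,x_0)=\lim_{t\uparrow T}\kappa_t\in[0,\infty).
\]
If $\kappa>0$, then $\gamma(t)-x_0=O(T-t)$. As $H\downarrow0$,
\begin{equation}\label{match}
\partial_x^jm^{T-H}(T,x_0)=\partial_x^jm(T-,x_0)+O(H^\infty)\qquad\text{for every }j\ge0,
\end{equation}
and, uniformly for $t\in[T-H,T]$ and $|x-x_0|\le\frac12H^{0.26}$,
\begin{equation}\label{taylor}
m^{T-H}(t,x)=Z_T-\tfrac12\kappa(x-x_0)^2+O(H+|x-x_0|^3).
\end{equation}
\end{lem}

\begin{proof}
On $[g(t),\gamma(t)]$ we have $Z_t\le m(t,\cdot)\le M_t$, and both bounds tend to $Z_T$. If $\limsup\gamma>x_0$, then $m(T-,\cdot)$ is constant on an interval. By analyticity $u(T-,\cdot)\equiv1$, which is impossible. So $\gamma\to x_0$, and hence $\chi\le x_0$.

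Increase $t_0$ so that $\chi(r)-g(r)\ge(T-r)^{0.26}$ on $[t_0,T)$. For $z>0$, each derivative of $Q(z/\sqrt s)$ is bounded by $Cz^{-n}e^{-z^2/(4s)}$ for some $n$. Therefore the integrand in \eqref{duh}, and each of its derivatives, is $O((T-r)^\infty)$ whenever
\[
t\le T\qquad\text{and}\qquad x-g(r)\ge\tfrac12(T-r)^{0.26}.
\]
We use this in three ways.

First, take $s=t_0$, $s'=t$ and $x\ge\chi(t)$. The condition holds for all $r\le t$, because $\chi$ is non-decreasing. So near $(T,x_0)$ every derivative of $m$ is bounded on $\{t<T,\ x\ge\chi(t)\}$. This region contains $\{x\ge x_0\}$, the curve $\gamma$, and the spatial segments between them. Hence $m(T-,\cdot)$ is smooth on $[x_0,\infty)$. Passing to the limit along $\gamma$ gives $m(T-,x_0)=Z_T$, $u(T-,x_0)=1$ and $\kappa_t\to\kappa$. Also $u(t,x_0)=1+O(T-t)$, which gives the bound on $\gamma-x_0$ when $\kappa>0$.

Second, take $s=T-H$ and $x=x_0$, and let $s'=t\uparrow T$. This proves \eqref{match}.

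Third, take $s=t_0$, $s'=T-H$ and $x\ge x_0-\frac12H^{0.26}$. This bounds the derivatives of $m^{T-H}$ on the region in \eqref{taylor}, uniformly in $H$. Taylor's formula at $(T,x_0)$ and \eqref{match} then give \eqref{taylor}.
\end{proof}

\subsection*{The slope does not vanish}

\begin{lem}\label{Finite}
Almost surely, $1-u(T-,\cdot)$ vanishes at $x_0$ to finite order.
\end{lem}

\begin{proof}
Let $N=N(q)$, and suppose that $1-u(T-,x)=O((x-x_0)^{N+2})$. Choose $x_R>x_0+N+2$, to the right of the front, such that $u\le1/2$ on $[q,T)\times[x_R,\infty)$. For $\rho\in(0,1]$, let $P_\rho$ be the caloric polynomial with
\[
P_\rho(T,x)=\prod_{j=1}^{N+1}(x-x_0-j\rho).
\]
These polynomials are bounded in $C^1$ on compact sets, uniformly in $\rho$.

Consider $w=1-u+\eta P_\rho$ on $\{q\le t<T,\ g(t)<x\le x_R\}$. By Lemma \ref{Sub}(c), we can fix $\eta>0$, independent of $\rho$, so that $w$ is positive near the front and at $x_R$, and so that $w(q,\cdot)$ has exactly $N$ zeros, all simple. By Angenent's theorem, $w(t,\cdot)$ has at most $N$ zeros for every $t<T$.

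At the points $x_0+(j+\frac12)\rho$, $0\le j\le N+1$, the values of $P_\rho(T,\cdot)$ alternate in sign and have size at least $c\rho^{N+1}$. For small $\rho$, the term $\eta P_\rho$ therefore dominates $1-u(T-,\cdot)$ at these points. So $w(t,\cdot)$ changes sign at least $N+1$ times for $t$ near $T$, a contradiction.
\end{proof}

A zero of finite order $k\ge2$ could be located in space and time, with very high accuracy, from the earlier state of the system. The noise is unlikely to take exactly the right value at such a predetermined time.

\begin{lem}\label{Nondeg}
Almost surely, $\kappa>0$.
\end{lem}

\begin{proof}
Fix integers $k\ge2$ and $R\ge1$. By Lemma \ref{Finite}, it is enough to exclude the event that $T<R$, $|x_0|<R$, and $m_x(T-,\cdot)$ has a zero of exact order $k$ at $x_0$.

Let $H=2^{-n}$. For $r\in H\mathbf Z\cap[q,R]$, consider the $\F_r$-measurable map
\[
F^r(t,x):=\bigl(\partial_x^{k-1}m^r,\ \partial_x^km^r\bigr)(t,x),\qquad t>r.
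\]
Since $|m_x|\le C_0$, its $C^2$ norm on $\{t\ge r+H/4\}$ is bounded by a deterministic power of $1/H$. The inverse function theorem therefore gives $p=p(k)$ such that the following holds for large $n$. If $t\ge r+H/2$ and $|\det DF^r(t,x)|\ge H$, then $F^r$ is injective on the ball of radius $H^p$ about $(t,x)$. Moreover, for $\rho\le H^p$, the image of the ball of radius $\rho$ contains the ball of radius $\rho H^p$ about $F^r(t,x)$.

Let $\mathcal Z_r$ be the set of zeros of $F^r$ in $[r+H/2,r+3H]\times[-R,R]$ at which $|\det DF^r|\ge H$. It is $\F_r$-measurable and has at most $CH^{-2p}$ elements. Let $B_n$ be the event that
\[
|Z_t-m^r(t,x)|\le H^{2p+3}\qquad\text{for some $r$ and some }(t,x)\in\mathcal Z_r .
\]
Given $\F_r$, each of these $Z_t$ is Gaussian with variance at least $\sigma_M^2H/2$. Thus
\[
\PP(B_n)\le C\,H^{-1}\,H^{-2p}\,H^{2p+5/2}=CH^{3/2},
\]
and almost surely only finitely many $B_n$ occur.

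Now suppose that the event to be excluded occurs. For large $n$, choose $r$ with $H<T-r\le2H$. By \eqref{match}, $F^r(T,x_0)=O(H^\infty)$ and $m^r(T,x_0)=Z_T+O(H^\infty)$. As $m^r$ is caloric, at $(T,x_0)$ we have
\[
2\det DF^r=(\partial_x^{k+1}m^r)^2-\partial_x^km^r\,\partial_x^{k+2}m^r\longrightarrow\bigl(\partial_x^{k+1}m(T-,x_0)\bigr)^2>0 .
\]
So $\mathcal Z_r$ has a point $(t,x)$ within $O(H^\infty)$ of $(T,x_0)$. Since $Z$ is H\"older continuous, $Z_t-m^r(t,x)=O(H^\infty)$. Hence $B_n$ occurs for all large $n$, which has probability zero.
\end{proof}

\subsection*{Counting the jumps}

Let $T$ be a critical time preceded by an interval of subcritical times. By Lemma \ref{First}, the three lemmas above apply to it. In particular, $m(T-,\cdot)<Z_T$ just to the right of $x_0$. So \eqref{jump} gives $x_1:=g(T)>x_0$, and $T$ is a jump time at which (iii) holds.

We claim that $T$ is followed by an interval of subcritical times, on which $N$ is smaller than it was just before $T$. By \eqref{jump} and analyticity, there is $r>0$ such that $u(T,\cdot)<1$ on $(x_1,x_1+3r]$. Also $u(T,\cdot)=0$ on $(-\infty,x_1]$. For $x\le x_1+r$ and small $s>0$,
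\[
u(T+s,x)\le u^T(T+s,x)\le1-Q(r/\sqrt s)+C_0Q(2r/\sqrt s)<1 .
\]
Since $g$ is right-continuous, Lemma \ref{Sub}(b) shows that these times are subcritical. Moreover, all their zeros lie to the right of $x_1+r$.

On $\{x\ge x_1+r\}$ the function $1-u$ is caloric across time $T$, and it is positive at $x=x_1+r$ for times near $T$. So its number of zeros in this region does not increase. Just before $T$ there was a further zero, $\gamma(t)$, to the left of the region. This proves the claim.

Given $t_*>0$, choose a subcritical time $t<t_*$. The first critical time after $t$, if there is one, is of the kind just considered, and by the claim so is each subsequent one. Each lowers $N$, so there are at most $N(t)$ of them. Hence the positive critical times are exactly the positive jump times, and (i) and (iii) follow. Part (ii) is Lemma \ref{Sub}(c). \qed

\section{Proof of Theorem \ref{Rate}}

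By Section 4, every positive jump time equals $S$ on $\mathcal E_q$ for some rational $q$. We fix $q$ and keep the notation of that section.

\subsection*{The almost sure rate}

By \eqref{dG} and the boundedness of $\kappa_t$,
\begin{equation}\label{ZG}
\sigma_M(W_{T-s}-W_T)=Z_T-Z_{T-s}=G_{T-s}+O(s).
\end{equation}
This equals $s^{1/2+o(1)}$, by Proposition \ref{Sep} and the H\"older continuity of $W$. Hence $J(h)=h^{1/2+o(1)}$. For small $h$, the minimum defining $J(h)$ is attained at some $s\le H:=h^{0.9}$. Put
\[
j:=\sigma_MJ(h),\qquad d:=\sqrt{2j/\kappa}=h^{1/4+o(1)} .
\]
We shall show that $x_0-g(T-h)\sim d$. Since $d=o(H^{0.26})$, the expansion \eqref{taylor} applies when $|x-x_0|\le2d$, and its error term is then $o(j)$. Fix $\eta\in(0,1/2)$.

\emph{Lower bound on the front.} Choose $t\in[T-H,T-h]$ with $Z_t=Z_T-j$, and let $x=x_0-(1+\eta)d$. For small $h$,
\[
m(t,x)\le m^{T-H}(t,x)=Z_T-(1+\eta)^2j+o(j)<Z_t .
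\]
So $x\notin[g(t),\gamma(t)]$. But $\gamma(t)=x_0+O(H)>x$, by Lemma \ref{Smooth}, and therefore $g(t)>x$. As $\Lambda$ is non-decreasing,
\[
g(T-h)\ge g(t)+Z_{T-h}-Z_t\ge x_0-(1+\eta)d-o(d).
\]

\emph{Upper bound on the front.} Let $v=h^{-0.6}$ and
\[
\Gamma(t)=x_0-(1-\eta)d-v(T-h-t),\qquad t\in[T-H,T-h].
\]
Then $vH=o(d)$ and $1/v=o(j)$. By Proposition \ref{Sep},
\[
g(T-H)\le x_0-H^{0.26}<\Gamma(T-H).
\]
If $g$ first met $\Gamma$ at a time $t\le T-h$, then Lemma \ref{Bar} and \eqref{taylor} would give
\[
Z_t=m(t,\Gamma(t))\ge m^{T-H}(t,\Gamma(t))-\frac{C_0}{2v}=Z_T-(1-\eta)^2j+o(j)>Z_T-j .
\]
This contradicts the definition of $J(h)$. Hence $g(T-h)<x_0-(1-\eta)d$.

Since $\eta$ was arbitrary, $x_0-g(T-h)\sim d$. Finally,
\[
\alpha(L_{T-}-L_{T-h})=x_0-g(T-h)-(Z_T-Z_{T-h})\sim d,
\]
and $\kappa=\alpha V'_{T-}(0)$. This proves \eqref{rate}.

\subsection*{The scaling limit}

For an integer $n$, let $S_n$ be the minimum of $S$, $q+n$ and the first time at which $\kappa_t>n$. By Lemma \ref{Smooth}, the events $\mathcal E_q\cap\{S_n=S\}$ exhaust $\mathcal E_q$, up to a null set. The event on which the second part of the theorem is conditioned is thus a countable union of subsets of such events, on each of which $T=S$. It suffices to treat one of them.

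By \eqref{dG} and Girsanov's theorem, there is an equivalent measure under which, on $\Omega_q$, the process $(M_{t\wedge S_n}-Z_t)/\sigma_M$, $t\ge q$, is a Brownian motion. On $\mathcal E_q\cap\{S_n=S\}$, the time $T$ is its first zero. That hitting time has a density, and therefore so does $T$.

By Williams' time reversal theorem \cite[Chapter VII, Section 4]{RY}, a Brownian motion reversed from its first zero is a three-dimensional Bessel process, run from the origin until a last passage time. After extending the probability space, we thus have such a Bessel process $R$ with $G_{T-s}=\sigma_MR_s$ for $s\le T-q$ on our event. Let $I(h)=\inf_{s\ge h}R_s$. For small $h$, this infimum is also attained at some $s\le h^{0.9}$, so \eqref{ZG} gives
\[
J(h)=I(h)+O(h^{0.9}).
\]
By Pitman's theorem \cite[Chapter VI, Section 3]{RY}, $I$ has the law of the running maximum of a standard Brownian motion.

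The process $R$ is the modulus of a three-dimensional Brownian motion, and Brownian scaling is mixing. Therefore $h^{-1/2}I(h\,\cdot)$ converges in law to a copy of $I$ under every absolutely continuous probability measure. In particular, it does so under $\PP$ conditioned on any non-null subset of our event, and it is asymptotically independent of $V'_{T-}(0)$. The ratio of the two sides of \eqref{rate}, evaluated at $hs$, tends to one uniformly in $s\in(0,1]$. The stated limit follows. \qed

\end{document}
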